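\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\def\le{\leqslant}\def\ge{\geqslant}
\def\eps{\varepsilon}
\def\bE{\mathbb E}\def\bF{\mathbb F}\def\bP{\mathbb P}
\def\bQ{\mathbb Q}\def\bR{\mathbb R}\def\bT{\mathbb T}\def\bZ{\mathbb Z}

\begin{document}
\title{Dissociated subsets and additive energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A set is dissociated if its subset sums are distinct. In 1965 Erd\H{o}s asked whether any $n$ real numbers include $\lfloor \log_2 n\rfloor$ that form a dissociated set. We show that they include $\log_2 n+(\frac13-o(1))\log_2\log_2 n$, which answers the question for all large $n$. The second term has the correct order of magnitude. We also show that small additive energy forces a larger dissociated subset, and we solve the corresponding problem in prime fields up to an additive constant.
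\end{abstract}
\maketitle

\section{Introduction}

Many extremal problems in additive number theory ask for the largest subset of $\{1,\ldots,n\}$ that avoids certain linear relations. Erd\H{o}s \cite{Erd1965} proposed replacing the interval by an arbitrary set of $n$ real numbers. For a fixed system of relations, Koml\'os, Sulyok and Szemer\'edi \cite{KSS} showed that this costs at most a constant factor. We consider distinct subset sums, where the relations have unbounded length and the answer is only logarithmic in $n$.

We begin with the definitions. Elements $x_1,\ldots,x_k$ of an abelian group are \emph{dissociated} if the only solution to
\begin{equation}\label{relation}
\eps_1x_1+\cdots+\eps_kx_k=0,\qquad \eps_i\in\{-1,0,1\},
\end{equation}
is $\eps_1=\cdots=\eps_k=0$. Such elements are necessarily distinct. For a finite set $A$, let $\dim(A)$ be the size of its largest dissociated subset, and put
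\[
f(n)=\min\{\dim(A): A\subset\bR,\ |A|=n\}.
\]
A greedy argument gives $f(n)\ge\log_3 n$. The following question from \cite{Erd1965} is Problem 963 in Bloom's list \cite{Bloom}.

\begin{question}\label{Q}
Is it true that $f(n)\ge\lfloor\log_2 n\rfloor$?
\end{question}

The closest earlier work is an argument of KoishiChan in the online discussion at \cite{Bloom}, which uses random dilations to obtain $f(n)\ge(1-o(1))\log_2 n$. An upper bound for $f(n)$ comes from the theorem of Erd\H{o}s and Moser \cite{EM}.

\begin{thm}\label{EMThm}
We have $\dim(\{1,\ldots,n\})\le\log_2 n+\frac12\log_2\log_2 n+O(1)$.
\end{thm}

Erd\H{o}s conjectured that the term $\frac12\log_2\log_2 n$ could be deleted. This was disproved in 2026 by the system GPT-6 Astra, as reported by Adamczewski and Bloom \cite[Appendix B.1]{AB}.

\begin{thm}\label{AstraThm}
The quantity $\dim(\{1,\ldots,n\})-\log_2 n$ is not bounded above.
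\end{thm}

Our main result shows that the powers of two can be beaten inside every large set of real numbers.

\begin{thm}\label{MainThm}
Let $A$ be a set of $n$ real numbers, where $n$ is large. Then
\[
\dim(A)\ge\log_2 n+\tfrac13\log_2\log_2 n-O(\log\log\log n).
\]
\end{thm}

\noindent Thus Question \ref{Q} has an affirmative answer for all large $n$. We recall that a gain of this size for intervals has been announced in the online discussion of Problem 1 at \cite{Bloom}. We have not been able to check this, and we claim no priority for the case of an interval.

We can also say something about the sets for which Theorem \ref{MainThm} is nearly sharp. The \emph{additive energy} of $A$ is
\[
E(A)=\#\{(a,b,c,d)\in A^4:a+b=c+d\}.
\]

\begin{thm}\label{EnergyThm}
Let $A$ be a set of $n$ real numbers, where $n$ is large, and write $E(A)=n^3/K$. Then
\[
\dim(A)\ge\log_2 n+\tfrac1{14}\log_2 K-O(\log\log n).
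\]
\end{thm}

\noindent A power saving in the energy therefore improves the leading term. By Theorem \ref{EMThm}, every set attaining $f(n)$ has energy at least $n^3(\log n)^{-O(1)}$.

The gain in Theorem \ref{MainThm} depends on the ordering of the real line. It is absent in prime fields, where our result is sharp.

\begin{thm}\label{FieldThm}
There is an absolute constant $C$ such that
\[
\dim(A)\ge\log_2|A|-C
\]
for every prime $p$ and every non-empty $A\subseteq\bF_p$.
\end{thm}

\noindent Only the value of $C$ can be improved, since $\dim(A)\le\log_2 p$ for every $A\subseteq\bF_p$.

One cannot deduce Theorem \ref{MainThm} simply by copying a dissociated subset of an interval into $A$. Dilations modulo $1$ copy configurations from compact groups, and a finite group of order $Q$ has no dissociated set of size exceeding $\log_2 Q$. Nor can we prescribe the relative sizes of elements of $A$, except that many of them are nearly equal. Nearly equal numbers do, however, detect the quantity $\eps_1+\cdots+\eps_k$ in \eqref{relation}. Accordingly, we call $x_1,\ldots,x_k$ \emph{affinely dissociated} if \eqref{relation} has no non-zero solution with $\sum\eps_i=0$. Equivalently, different subsets of the same size have different sums.

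\begin{thm}\label{AffineThm}
For every large $k$ there are $k$ affinely dissociated elements in some cyclic group $\bZ/Q\bZ$ with
\[
Q\ll 2^k\Bigl(\frac{\log k}{k}\Bigr)^{1/3}.
\]
\end{thm}

\noindent Counting subsets of size $\lfloor k/2\rfloor$ shows that $Q\gg2^kk^{-1/2}$ is necessary.

Two matters remain open. We do not answer Question \ref{Q} for small $n$, and we do not close the gap between the coefficients $\frac13$ and $\frac12$ in Theorems \ref{MainThm} and \ref{EMThm}.\\

In sections \ref{s2} and \ref{s3} we show that a random dilate of an arbitrary set is likely to meet a prescribed box. Theorem \ref{FieldThm} follows quickly, in section \ref{s4}. Sections \ref{s5} and \ref{s6} contain the proof of Theorem \ref{AffineThm}. We combine these ingredients in section \ref{s7} to prove Theorem \ref{MainThm}, and we prove Theorem \ref{EnergyThm} in section \ref{s8}.

We write $\bT=\bR/\bZ$, and $\|x\|$ for the distance from $x$ to the nearest integer. A subscript on a logarithm denotes its base. The constants implicit in $O(\cdot)$ and $\ll$ are absolute unless otherwise indicated.

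\section{An overlap estimate}\label{s2}

Let $p$ be a prime. For $\lambda\in\bF_p^\times$, consider the lattice
\[
\Lambda_\lambda=\{(u,v)\in\bZ^2:v\equiv\lambda u \pmod p\},
\]
which has covolume $p$. The \emph{height} $H(\lambda)$ is the least value of $\max(|u|,|v|)$ over its non-zero vectors. The pigeonhole principle gives $H(\lambda)\le\sqrt p$. A shortest vector therefore has both coordinates non-zero modulo $p$, and it determines $\lambda$. Hence
\begin{equation}\label{heights}
\#\{\lambda\in\bF_p^\times:H(\lambda)\le h\}\le2h^2.
\end{equation}

\begin{lemma}\label{overlap}
Let $I\subseteq\bF_p$ consist of $R\ge\sqrt p$ consecutive residues. Then
\[
\#\{x\in I:\lambda x\in I\}\le\frac{R^2}{p}+O\Bigl(\frac{R}{H(\lambda)}\Bigr).
\]
\end{lemma}

\begin{proof}
Write $H=H(\lambda)$, and note that $H\le R$. We are counting points of $\Lambda_\lambda$ in a square of side $R$. A reduced basis of $\Lambda_\lambda$ has vectors of lengths $\asymp H$ and $\asymp p/H$.

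If $R\ge p/H$, attach a fundamental parallelogram to each point counted. Comparing areas, the number of points is at most
\[
\frac{(R+O(p/H))^2}{p}=\frac{R^2}{p}+O\Bigl(\frac RH\Bigr).
\]
If $R<p/H$, cover the lattice by lines parallel to its shortest vector. These lines are $\gg p/H$ apart, so $O(1)$ of them meet the square. Each contributes $O(R/H)$ points.
\end{proof}

\section{The variance estimate}\label{s3}

For a single dilation, summing the overlaps leads to a GCD sum, which may be large. In metric problems such sums are commonly truncated, as in \cite[Chapter 4]{Har} and \cite{BCGW}. We instead use several independent dilations, each with only moderate precision. As in Gallagher's work on simultaneous approximation \cite{Gal}, the most important of the resulting sums then converges.

For $\alpha\in\bF_p^d$, define a homomorphism $\phi_\alpha:\bF_p\to\bT^d$ by $\phi_\alpha(b)=b\alpha/p$. A \emph{box} in $\bT^d$ is a product of closed arcs, where the whole circle counts as an arc.

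\begin{prop}\label{hitting}
Let $B\subseteq\bF_p^\times$ have size $m$. Let $U\subseteq\bT^d$ be a box whose sides all have length at least $m^{-2/5}$, and put $\mu=m\operatorname{vol}(U)$. If $\alpha\in\bF_p^d$ is uniformly random, then
\[
\bP\bigl(\#\{b\in B:\phi_\alpha(b)\in U\}\le\mu/2\bigr)\ll_d\mu^{-1}+m^{-1/10}.
\]
\end{prop}

\begin{proof}
We may assume that $m$ is large in terms of $d$. Let $\ell_i$ be the length of the $i$th arc, and let $\rho_i$ be the proportion of $x\in\bF_p$ for which $x/p$ lies in it. Since $m<p$, we have
\[
\rho_i=\ell_i(1+O(p^{-3/5})),\qquad \rho_ip\ge\sqrt p.
\]
For $S\subseteq\{1,\ldots,d\}$ put $\rho_S=\prod_{i\in S}\rho_i$, and let $\rho=\rho_1\cdots\rho_d$. If $Z$ denotes the number in the statement, then $\bE Z=m\rho\ge3\mu/4$.

The coordinates of $\alpha$ are independent, so Lemma \ref{overlap} gives
\[
\bE Z^2\le\rho^2\sum_{a,b\in B}\prod_{i\le d}\Bigl(1+\frac{O(1)}{\rho_iH(b/a)}\Bigr).
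\]
Expanding the product, we obtain
\[
\frac{\operatorname{Var}Z}{(\bE Z)^2}\ll_d\sum_{S\ne\emptyset}\frac1{m\rho_S}\max_{a\in B}\sum_{b\in B}H(b/a)^{-|S|}.
\]
For fixed $a$, the $j$th smallest of the heights $H(b/a)$ is at least $\sqrt{j/2}$, by \eqref{heights}. The inner sum is therefore $O(\sqrt m)$ if $|S|=1$, is $O(\log m)$ if $|S|=2$, and is $O(1)$ if $|S|\ge3$. In the first two cases we use $\rho_i\gg m^{-2/5}$, and in the third we use $\rho_S\ge\rho$. Thus
\[
\frac{\operatorname{Var}Z}{(\bE Z)^2}\ll_d m^{-1/10}+m^{-1/5}\log m+\mu^{-1},
\]
and Chebyshev's inequality completes the proof.
\end{proof}

We shall often use Proposition \ref{hitting} together with the following observation.

\begin{lemma}\label{rounding}
Let $\phi$ be a homomorphism from an abelian group to $\bT$, and let $R$ be a positive integer. Let $x_i$ be elements of the group and $z_i$ integers, such that
\[
\sum_i\|\phi(x_i)-z_i/R\|<1/R.
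\]
If $\sum\eps_ix_i=0$ with $\eps_i\in\{-1,0,1\}$, then $\sum\eps_iz_i\equiv0\pmod R$.
\end{lemma}

\begin{proof}
The triangle inequality gives $\|R^{-1}\sum\eps_iz_i\|<1/R$.
\end{proof}

\section{The prime field case}\label{s4}

Here we prove Theorem \ref{FieldThm}. Let $B=A\setminus\{0\}$ and $m=|B|$. Let $c>0$ be a small absolute constant. By enlarging $C$, we may assume that $m$ is large in terms of $c$. Let $k$ be the largest integer with $8^k\le cm$, and put
\[
\delta=2^{-k-2},\qquad w_j=(3/2)^j,\qquad t_j=3\cdot2^j-2w_j,\qquad \eta_j=\tfrac1{25}(9/10)^j.
\]
Since $t_0=1$ and $t_{j+1}=2t_j+w_j$, we have
\begin{equation}\label{ladder}
t_j=1+\sum_{l<j}(t_l+w_l).
\end{equation}

For $1\le i\le3$ and $0\le j<k$, define a box $U_{i,j}\subset\bT^3$ as follows. Its $i$th side is $[\delta t_j,\delta(t_j+w_j)]$. Its earlier sides are $[-\delta\eta_j,\delta\eta_j]$, and its later sides are $\bT$. Every side has length $\gg(9/20)^k\gg m^{-0.39}$, and
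\[
m\operatorname{vol}(U_{i,j})\gg m\delta^3w_j\eta_j^2\gg c^{-1}(6/5)^j.
\]
By Proposition \ref{hitting}, the probability that $\phi_\alpha(B)$ misses at least one of these boxes is $O(c+m^{-1/10}\log m)$, which is less than $1$. We may therefore fix $\alpha$ and elements $x_{i,j}\in B$ with $\phi_\alpha(x_{i,j})\in U_{i,j}$.

Suppose that $\sum\eps_{i,j}x_{i,j}=0$ is a non-trivial relation of the form \eqref{relation}. Let $i$ be least such that some $\eps_{i,j}$ is non-zero. Apply the $i$th coordinate of $\phi_\alpha$, using the real representatives specified by the boxes. By \eqref{ladder}, the terms with first index $i$ have a sum of absolute value between $\delta$ and $\delta t_k\le3/4$. The other terms contribute at most $2\delta\sum_j\eta_j\le4\delta/5$ in absolute value. As $\delta\le1/4$, the total is not an integer, which is a contradiction. Hence
\[
\dim(A)\ge3k\ge\log_2|A|-O(1).
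\]

\section{Flows and sign changes}\label{s5}

We now begin the proof of Theorem \ref{AffineThm}. The aim is to find $s$ dissociated elements in a group of order $O(2^s)$, all lying in one coset of a subgroup of large index. Our group is a twisted version of the sandpile group of a directed strip; see \cite{HLMPPW} for the untwisted theory. Relations are excluded by a variation diminishing argument, of the kind familiar from total positivity \cite{Kar}. As we recall it, the proof of Theorem \ref{AstraThm} also exploits a sign obstruction around a cycle, though in a different construction.

Let $q=2w+1$ be a large prime. Fix an even integer $T$ such that
\[
3q^2\log q\le T\le3q^2\log q+4,\qquad q\nmid T.
\]
A \emph{site} is a pair of integers $v=(\tau,y)$ with
\[
0\le\tau\le T,\qquad 0<y<q,\qquad y\equiv\tau\pmod 2.
\]
The $w$ sites with a given value of $\tau$ form a \emph{layer}. Let $V$ be the set of sites with $\tau<T$, and put
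\[
s=|V|=wT\asymp q^3\log q.
\]
For $v=(\tau,y)\in V$ we write $v^\pm=(\tau+1,y\pm1)$.

Let $m_1,\ldots,m_w$ be positive integers congruent to $-1$ modulo $q$; they will be chosen in the next section. Let $G$ be the abelian group with a generator $X(v)$ for each site $v$, subject to the relations
\begin{align}
X(v^+)+X(v^-)-2X(v)&=0\qquad(v\in V),\label{harmonic}\\
X(T,2i)+m_iX(0,2i)&=0\qquad(1\le i\le w).\label{twist}
\end{align}
Here $X(\tau,0)$ and $X(\tau,q)$ are interpreted as zero. Define
\[
t_v=X(v^+)-X(v)\qquad(v\in V).
\]
The assignment $X(\tau,y)\mapsto y$ respects all of these relations modulo $q$. It therefore defines a homomorphism $\chi:G\to\bZ/q\bZ$, and
\begin{equation}\label{chi}
\chi(t_v)=1\qquad(v\in V).
\end{equation}

\begin{prop}\label{dissociated}
The elements $t_v$, for $v\in V$, are dissociated in $G$.
\end{prop}

\begin{proof}
Suppose that $\sum\eps_vt_v=0$, with $\eps_v\in\{-1,0,1\}$. Then there are integers $c_v$ and $e_i$ for which
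\begin{multline}\label{free}
\sum_{v\in V}\Bigl((c_v+\eps_v)X(v^+)+c_vX(v^-)-(2c_v+\eps_v)X(v)\Bigr)\\
=\sum_{i\le w}e_i\bigl(X(T,2i)+m_iX(0,2i)\bigr)
\end{multline}
holds in the free abelian group on the sites. We regard $c_v+\eps_v$ as a flow from $v$ to $v^+$, and $c_v$ as a flow from $v$ to $v^-$. Put
\[
u(v)=2c_v+\eps_v\quad(v\in V),\qquad u(T,2i)=e_i.
\]
Comparing coefficients in \eqref{free}, we see that at each site with $\tau\ge1$ the value of $u$ is the sum of the incoming flows. At the first layer we obtain
\begin{equation}\label{flip}
u(0,2i)=-m_iu(T,2i)\qquad(1\le i\le w).
\end{equation}
The two flows leaving $v\in V$ are integers which differ by at most $1$, and their sum is $u(v)$. Consequently each is either zero or has the same sign as $u(v)$. In particular, both vanish if $u(v)=0$.

Form a word $W_\tau$ in the letters $+$ and $-$ by reading the signs of $u(\tau,y)$ in order of increasing $y$, ignoring zeros, and collapsing each run of equal signs to one letter. We claim that $W_{\tau+1}$ is a subsequence of $W_\tau$. Indeed, choose sites $(\tau+1,y_1),\ldots,(\tau+1,y_r)$, with $y_1<\cdots<y_r$, whose signs spell $W_{\tau+1}$. The $j$th of these receives a flow of its own sign from some site $(\tau,y_j')$ with $|y_j'-y_j|=1$, and $u(\tau,y_j')$ has that sign too. Since $y_{j+1}\ge y_j+2$, we have $y_{j+1}'\ge y_j'$. Equality is impossible because the signs alternate, and the claim follows.

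Thus $W_T$ is a subsequence of $W_0$. By \eqref{flip}, it is also the word obtained from $W_0$ by changing every sign. The two words have the same length, so they are equal, and hence both are empty. It follows that every $W_\tau$ is empty. So $u$ vanishes identically, all of the flows vanish, and $\eps_v=0$ for every $v$.
\end{proof}

\section{Making the group cyclic}\label{s6}

Proposition \ref{hitting} is useful only in bounded dimension, so we must control the number of generators of $G$ as well as its order. For this we use Iwaniec's bound for Jacobsthal's function \cite{Iwa}.

\begin{lemma}\label{jacobsthal}
There is an absolute constant $C_0$ with the following property. Given at most $r$ primes, where $r\ge2$, any interval of length $C_0(r\log r)^2$ contains an integer divisible by none of them.
\end{lemma}

By the Chinese remainder theorem, we may equally well avoid one arbitrary residue class modulo each of the primes.

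\begin{prop}\label{cyclic}
The integers $m_i$ can be chosen so that $G$ is cyclic and $|G|\le2^{s+1}$.
\end{prop}

\begin{proof}
Let $X_\tau$ be the column vector of generators in layer $\tau$. Let $P$ be the $w\times w$ matrix with ones on the diagonal and superdiagonal, and zeros elsewhere. The relations \eqref{harmonic} say that $2X_\tau=PX_{\tau+1}$ for even $\tau$, and that $2X_\tau=P^{\mathsf t}X_{\tau+1}$ for odd $\tau$. As $\det P=1$, we may use them to eliminate every layer but the first. This gives $X_T=NX_0$, where
\[
N=(4S^{-1})^{T/2},\qquad S=PP^{\mathsf t}.
\]
The matrix $N$ is integral, symmetric and positive definite, with determinant $2^s$. Writing $M=\operatorname{diag}(m_1,\ldots,m_w)$, we deduce from \eqref{twist} that
\[
G\cong\bZ^w/(N+M)\bZ^w.
\]

The matrix $S$ is the square of the adjacency matrix of the path on $\{1,\ldots,q-1\}$, restricted to the even vertices. Its eigenvalues are $4\cos^2(\pi j/q)$ for $1\le j\le w$. Since
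\[
1/q\le\cos(\pi j/q)\le\exp(-\pi^2/(2q^2))\qquad(1\le j\le w),
\]
the eigenvalues of $N$ lie between $q^{12}$ and $q^T$. We shall choose every $m_i$ to be at most $q^8$, and then
\[
|G|=\det(N+M)\le(1+q^{-4})^w\det N\le2^{s+1}.
\]
It remains to arrange that $N+M$ has corank at most $1$ modulo every prime.

Modulo $q$ this holds automatically. The eigenvalues of $S$ are $2+\zeta^j+\zeta^{-j}$, where $\zeta=e^{2\pi i/q}$. Reducing modulo $1-\zeta$, we see that the characteristic polynomial of $S$ over $\bF_q$ is $(x-4)^w$. As $S$ is tridiagonal with ones next to the diagonal, the matrix $S-4I$ has corank at most $1$. Hence over $\bF_q$ we have $4S^{-1}=I+Y$, with $Y$ nilpotent of corank $1$, and
\[
N+M=(I+Y)^{T/2}-I=Y\Bigl(\frac T2I+\binom{T/2}{2}Y+\cdots\Bigr).
\]
The last factor is invertible because $q\nmid T$, so $N+M$ has corank $1$.

For the other primes we choose $m_1,\ldots,m_w$ in turn. Let $N_i$ be the leading $i\times i$ block of $N+M$. We ensure that $N_i$ has corank at most $1$ modulo every prime $p\ne q$. For $i=1$ there is nothing to prove, and we take $m_1=q-1$.

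Let $i\ge2$, and suppose that $m_1,\ldots,m_{i-1}$ have been chosen. If $p\nmid\det N_{i-1}$, then $N_i$ has rank at least $i-1$ modulo $p$, whatever the value of $m_i$. If $p\mid\det N_{i-1}$ and $p\ne q$, then by induction $N_{i-1}$ has a minor of order $i-2$ which is non-zero modulo $p$. (The empty minor is $1$.) Bordering it with the $i$th row and column gives a minor of $N_i$ of order $i-1$. Modulo $p$ this is a non-constant linear function of $m_i$, so $m_i$ need only avoid one residue class.

Now $1\le\det N_{i-1}\le(q^T+q^8)^w$, so this determinant has $O(q^3\log^2q)$ prime factors. Write $m_i=qx-1$. By Lemma \ref{jacobsthal}, all of the forbidden classes are avoided by some positive integer $x\ll q^6\log^6q$. Then $m_i\le q^8$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{AffineThm}]
By Bertrand's postulate, we may choose a prime $q\asymp(k/\log k)^{1/3}$ for which $s\le k$. Take $G$ as in Proposition \ref{cyclic}. By \eqref{chi}, the kernel of $\chi$ is a cyclic group of order at most $2^{s+1}/q$. Fix $v_0\in V$. The $s$ elements $t_v-t_{v_0}$ lie in this kernel, and they are affinely dissociated by Proposition \ref{dissociated}.

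If $r_1,\ldots,r_j$ are affinely dissociated modulo $Q$, then $2r_1,\ldots,2r_j,1$ are affinely dissociated modulo $2Q$, since parity forces the last coefficient in any relation to vanish. Applying this $k-s$ times gives $k$ affinely dissociated elements in a cyclic group of order at most $2^{k+1}/q$.
\end{proof}

\section{Lifting to an arbitrary set}\label{s7}

In this section we prove Theorem \ref{MainThm}. Copying the configuration of Theorem \ref{AffineThm} into $A$ by means of Lemma \ref{rounding} wastes a power of $\log n$ in precision, which is more than the configuration gains. We recover almost all of this loss by copying a second, much shorter, configuration at the same time.

First we make some reductions. A suitable $\bQ$-linear functional on the span of $A$ maps $A$ injectively into $\bZ$, and elements with dissociated images are themselves dissociated. Changing the signs of elements does not affect dissociativity. We may therefore suppose that $A$ is a set of between $(n-1)/2$ and $n$ positive integers. Put $L=\log_2 n$.

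Suppose that $A$ meets at least $4L$ of the intervals $[2^j,2^{j+1})$. Keeping only the values of $j$ of the more common parity, we find at least $2L$ elements, each more than twice the preceding one. These are dissociated, and the theorem follows.

Otherwise, let $A_2$ consist of the smallest $\lfloor|A|/2\rfloor$ elements of $A$. The remaining elements can be covered by $O(L^2)$ intervals $[y,(1+1/L)y]$ with $y\in A\setminus A_2$. Hence there are a number $y$ and a set $A_1\subseteq A$ such that
\begin{equation}\label{sizes}
A_1\subset[y,(1+1/L)y],\quad |A_1|\gg n/L^2,\qquad A_2\subset[1,y],\quad|A_2|\gg n.
\end{equation}
We regard both sets as subsets of $\bF_p^\times$, for some prime $p>\max A$.

Let $g=\lceil8\log_2L\rceil$, and let $k$ be the largest integer such that
\begin{equation}\label{choicek}
8^k\le\frac{nL^{1/3}}{2^gg^9}.
\end{equation}
Then $3k\le L$ and $k\sim L/3$. Let $r_1,\ldots,r_k\in\bZ/Q\bZ$ be given by Theorem \ref{AffineThm}. Since $\log k\asymp g$, we have
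\begin{equation}\label{order}
4^kQ\ll\frac{n}{2^gg^{26/3}}.
\end{equation}
We work in $\bT^5$, with the moduli
\[
(R_1,\ldots,R_5)=(Q,\ 2^k,\ 2^k,\ g+2,\ 2^g).
\]
Let $z_1,\ldots,z_{3k}$ be the vectors
\[
(r_j,0,0,1),\qquad(0,2^{j-1},0,1),\qquad(0,0,2^{j-1},1)\qquad(1\le j\le k),
\]
with those of the first type listed first. For $1\le j\le g$, let $z_j'=(0,0,0,0,2^{j-1})$. Define the boxes
\begin{align*}
U_i&=\Bigl\{\theta\in\bT^5:\Bigl\|\theta_l-\frac{z_{i,l}}{R_l}\Bigr\|\le\frac1{4LR_l}\text{ for }1\le l\le4\Bigr\},\\
U_j'&=\Bigl\{\theta\in\bT^5:\Bigl\|\theta_l-\frac{z'_{j,l}}{R_l}\Bigr\|\le\frac1{4gR_l}\text{ for }1\le l\le5\Bigr\}.
\end{align*}
All of their sides have length at least $n^{-1/3-o(1)}$. By \eqref{sizes} and \eqref{order},
\[
|A_1|\operatorname{vol}(U_i)\gg\frac{n}{L^6g4^kQ}\gg L^2,\qquad
|A_2|\operatorname{vol}(U_j')\gg\frac{n}{g^62^g4^kQ}\gg g^{8/3}.
\]
By Proposition \ref{hitting}, the probability that $\phi_\alpha(A_1)$ misses some $U_i$, or that $\ph_\alpha(A_2)$ misses some $U_j'$, is
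\[
\ll L^{-1}+g^{-5/3}+n^{-1/11}=o(1).
\]
We may therefore fix $\alpha\in\bF_p^5$, and elements $a_1,\ldots,a_{3k}\in A_1$ and $b_1,\ldots,b_g\in A_2$, such that $\phi_\alpha(a_i)\in U_i$ and $\phi_\alpha(b_j)\in U_j'$.

We claim that these $3k+g$ integers are dissociated. Suppose that
\[
\sum_{i\le3k}\eps_ia_i+\sum_{j\le g}\eps_j'b_j=0,\qquad\eps_i,\eps_j'\in\{-1,0,1\},
\]
and put $c=\sum_i\eps_i$. By \eqref{sizes},
\[
|c|y\le\sum_{i\le3k}(a_i-y)+\sum_{j\le g}b_j\le(g+1)y.
\]
In each of the first four coordinates, the total distance from the centres of the boxes is at most $1/(2R_l)$, so Lemma \ref{rounding} applies. The fourth coordinate shows that $g+2$ divides $c$, whence $c=0$. The numbers $1,2,\ldots,2^{k-1}$ are dissociated modulo $2^k$, so the second and third coordinates show that $\eps_i=0$ for $i>k$. Using the first coordinate, we now have
\[
\sum_{i\le k}\eps_i=0,\qquad\sum_{i\le k}\eps_ir_i\equiv0\pmod Q,
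\]
and so every $\eps_i$ vanishes. Only the $b_j$ remain in the relation. Applying Lemma \ref{rounding} to them in the fifth coordinate shows that every $\eps_j'$ vanishes too.

This proves the claim, and \eqref{choicek} gives
\[
\dim(A)\ge3k+g\ge\log_2 n+\tfrac13\log_2L-9\log_2g-3.
\]
As $g\asymp\log\log n$, the proof of Theorem \ref{MainThm} is complete.

\section{Sets of small energy}\label{s8}

Finally, we prove Theorem \ref{EnergyThm}. Detecting two elements separately uses a factor of $4$ in precision, whereas forcing their coefficients to be opposite uses only a factor of $3$. The pair then enters the relation through its difference, and a set of small energy has differences to spare.

Put $L=\log_2 n$, and note that $1\le K\le n$. If $K\le54^3L^{20}$, the result follows from Theorem \ref{MainThm}. Otherwise, let $j\ge1$ be the largest integer with $54^{3j}\le K/L^{20}$, and put $J=3j$. Let $k$ be the largest integer with $8^k\le n/(3^JL^8)$. Then
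\begin{equation}\label{ranges}
3^J\le n^{0.28},\qquad2^J\le n^{0.18},\qquad2J+3k\le2L.
\end{equation}
Apply a $\bQ$-linear functional which is integer-valued on $A$ and injective on $A+A$, and then reduce modulo a sufficiently large prime $p$. This preserves the size and the energy of $A$, so we may suppose that $A\subset\bF_p$.

Let $z_0=0$, and let $z_1,\ldots,z_J\in\bZ^3$ be the vectors $3^he_l$, where $0\le h<j$ and $e_1,e_2,e_3$ is the standard basis. For $0\le i\le J$, let $A_i$ be the set of non-zero $a\in A$ for which every coordinate of $\phi_\alpha(a)$ is within $1/(4L3^j)$ of the corresponding coordinate of $z_i/3^j$. By \eqref{ranges} and Proposition \ref{hitting}, we may fix $\alpha\in\bF_p^3$ so that
\[
|A_i|\gg\frac{n}{3^JL^3}\qquad(0\le i\le J).
\]
For $1\le i\le J$, let $D_i=(A_i-A_i)\setminus\{0\}$. The Cauchy--Schwarz inequality gives
\[
|D_i|+1\ge\frac{|A_i|^4}{E(A)}\gg\frac{nK}{81^JL^{12}}\ge(2/3)^JnL^8.
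\]

Next choose $\beta\in\bF_p^4$ at random. Let $y_1,\ldots,y_{3k}\in\bZ^3$ be the vectors $2^he_l$ with $0\le h<k$. We seek elements $b_1,\ldots,b_{3k}\in A_0$ and $d_i\in D_i$, for $1\le i\le J$, with the following properties.
\begin{enumerate}
\item The first three coordinates of $\phi_\beta(b_h)$ are within $1/(4L2^k)$ of those of $y_h/2^k$.
\item The first three coordinates of $\phi_\beta(d_i)$ are within $1/(4L2^k)$ of zero, and the fourth is within $1/(4L2^J)$ of $2^{i-1}/2^J$.
\end{enumerate}
The sets $A_0$ and $D_i$ have size at least $(n/3^J)^{1-o(1)}$. By \eqref{ranges}, the sides of the boxes have length at least $(n/3^J)^{-1/3-o(1)}$. So Proposition \ref{hitting} applies, with $\mu\gg L^2$ in (1) and $\mu\gg L^{12}$ in (2). There are $O(L)$ boxes, and hence a suitable $\beta$ exists.

Write $d_i=x_i-x_i'$ with $x_i,x_i'\in A_i$, and suppose that
\[
\sum_{i\le J}(\eps_ix_i+\eps_i'x_i')+\sum_{h\le3k}\eta_hb_h=0,\qquad\eps_i,\eps_i',\eta_h\in\{-1,0,1\}.
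\]
Applying Lemma \ref{rounding} to the coordinates of $\phi_\alpha$ gives
\[
\sum_{i\le J}(\eps_i+\eps_i')z_i\equiv0\pmod{3^j}.
\]
Since $|\eps_i+\eps_i'|\le2$, consideration of the least power of $3$ with a non-zero coefficient in each coordinate shows that $\eps_i'=-\eps_i$ for all $i$. The relation now reads
\[
\sum_{i\le J}\eps_id_i+\sum_{h\le3k}\eta_hb_h=0.
\]
By Lemma \ref{rounding}, the first three coordinates of $\phi_\beta$ force every $\eta_h$ to vanish, and the fourth then forces every $\eps_i$ to vanish. Therefore
\[
\dim(A)\ge2J+3k\ge\log_2 n+\frac{\log(4/3)}{\log54}\log_2K-O(\log L).
\]
As $\log(4/3)/\log54=0.072\ldots>1/14$, this proves Theorem \ref{EnergyThm}.

\end{document}
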